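\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Fill}{\operatorname{Fill}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Sm}{\operatorname{Sm}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Families of symplectic fillings of links of\\ quotient surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
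\maketitle

\begin{abstract}
For a quotient surface singularity other than $E_6$, $E_7$ and $E_8$, we prove that the moduli space of exact symplectic fillings of the link is weakly homotopy equivalent to the complement of the discriminant in the base of the semiuniversal deformation. This determines the homotopy type of the compactly supported symplectomorphism group of every such filling. In particular, the symplectic mapping class group is a product of Artin groups.
\end{abstract}

\section{Introduction}

The link $L$ of a normal surface singularity $V$ is a contact manifold, and the Milnor fibre of any smoothing of $V$ is a symplectic filling of $L$. A basic question is how much of the deformation theory of $V$ can be recovered from the symplectic fillings of $L$.

For quotient singularities $V=\C^2/G$ the minimal fillings are classified. The cones over rational normal curves were treated by McDuff \cite{Mc}, the simple singularities by Ohta and Ono \cite{OO1}, the cyclic quotients by Lisca \cite{Li}, and the general case by Bhupal and Ono \cite{BO}. N\'emethi and Popescu-Pampu \cite{NP} and Park, Park, Shin and Urz\'ua \cite{PPSU} then matched these lists with the Milnor fibres. These results compare two finite sets. Each of the two is naturally the set of components of a space, and in this paper we compare the spaces.

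Let $\omega_0$ be the flat symplectic form on $V\setminus 0$. By an \emph{exact filling} of $L$ we mean a connected exact symplectic manifold $X$, together with an identification of the complement of a compact set with the end of $(V,\omega_0)$. Thus $X$ is the completion of a Liouville filling. Isomorphisms are symplectomorphisms which respect the identifications near infinity, so the automorphism group of $X$ is the group $\Symp_c(X)$ of compactly supported symplectomorphisms. Families of exact fillings are classified by the space
$$\Fill(V)=\coprod_{[X]} B\Symp_c(X).$$
On the algebraic side, let $\Def(V)$ be the base of the semiuniversal deformation, and let $\Sm(V)\subset\Def(V)$ be the open set over which the fibres are smooth. The family of Milnor fibres defines a map
$$\mu\colon \Sm(V)\longrightarrow \Fill(V).$$
On $\pi_0$ it sends a smoothing component to its Milnor fibre, and on $\pi_1$ it is the symplectic monodromy. Here is our main result.

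\begin{theorem}\label{thm:main}
The map $\mu$ is a weak homotopy equivalence if
\begin{enumerate}[\rm (a)]
\item $V$ is a quotient surface singularity other than $E_6$, $E_7$, $E_8$, or
\item $V$ is a weighted homogeneous singularity whose minimal resolution graph has three arms and a rational central curve of self-intersection number at most $-3$.
\end{enumerate}
Equivalently, every exact filling $X$ is the Milnor fibre over exactly one component $\Sm_X$ of $\Sm(V)$, and $\Symp_c(X)$ is weakly homotopy equivalent to the loop space $\Omega\Sm_X$.
\end{theorem}

For a quotient singularity, the components of $\Def(V)$ correspond to the P-resolutions of Koll\'ar and Shepherd-Barron \cite{KSB}. This makes the answer explicit.

\begin{corollary}\label{cor:mcg}
In case {\rm (a)}, let $X$ be an exact filling and $W\to V$ the corresponding P-resolution. Then $\pi_0\Symp_c(X)$ is a product of Artin groups, one for each singular point of $W$. A rational double point contributes the Artin group of its own type. A point $\frac1{dn^2}(1,dna-1)$ with $n\ge2$ contributes the Artin group of type $B_d$.
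\end{corollary}

The group $\Symp_c$ was computed for $\C^2$ by Gromov \cite{Gr}, for $T^*S^2$ by Seidel \cite{Se}, for $T^*\R P^2$ by Evans \cite{Ev}, for the $A_n$ Milnor fibres by Evans \cite{Ev} and Wu \cite{Wu}, and recently for the rational homology balls $B_{p,q}$ by Adaloglou, Bargall\'o i G\'omez and Hauber \cite{ABH}. In all these cases its components are contractible. Theorem~\ref{thm:main} shows that this is not so in general. For example, the Stein disc bundle over $S^2$ of Euler number $-n$ which fills the standard $L(n,1)$ has
$$\Symp_c\simeq \Omega S^{2n-3}.$$

The idea of obtaining nontrivial families of symplectic forms from deformations of such singularities is due to Kronheimer \cite{Kr}. The closest precedent for our method is the theorem of Abreu, Granja and Kitchloo \cite{AGK} that the compatible complex structures on a rational ruled surface form a weakly contractible space. For symplectic mapping class groups of closed rational surfaces see Li, Li and Wu \cite{LLW}, and for individual fillings of Seifert links see Choi and Park \cite{CP}. Our argument does not cover $E_6$, $E_7$ and $E_8$. The difficulty is explained at the end of the paper.

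\section{Preliminaries}\label{sec:prelim}

The proof has three steps. First we close up a family of fillings by a divisor $D$, as is done for a single filling in \cite{BO}, and replace the symplectic forms by almost complex structures. Next we deform these structures to integrable ones. Last, we use Pinkham's theory to recognize a family of complex pairs as a family of smoothings. The second step is the main one. During the deformation no closed holomorphic curve may appear in the complement of $D$, for then no taming form would be exact there. We ensure this by working with a ruling which has a fibre inside $D$. This section contains the tools.

All families are smooth and are parametrized by a compact manifold $S$, possibly with corners. A property of a family of structures on $Z$ holds \emph{near} a subset of $S\times Z$ if it holds on an open neighbourhood of that subset in $S\times Z$. Spaces of objects which are standard near infinity carry the direct limit topology, and weak homotopy equivalences are tested on families over discs. We identify $H_2$ and $H^2$ of a closed oriented $4$-manifold. We say that $J$ is \emph{tamed in the class} $a$ if some symplectic form of class $a$ tames $J$. Such forms make up a convex set, so they can be chosen smoothly in families.

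\begin{theorem}[McDuff \cite{Mc}, see also \cite{We}]\label{thm:McDuff}
Let $J$ be a tame almost complex structure on a closed symplectic $4$-manifold $Z$, and let $F$ be an embedded $J$-holomorphic sphere with $F^2=0$. Then $b_2^+(Z)=1$, and a neighbourhood of $F$ is fibred by $J$-holomorphic spheres. If all stable $J$-holomorphic curves of genus zero in the class $F$ are embedded spheres, then they are the fibres of a smooth sphere bundle $Z\to\Sigma$, which depends smoothly on $J$.
\end{theorem}

\begin{theorem}[Ohta--Ono \cite{OO2}]\label{thm:OO}
Let $C$ be a pseudoholomorphic rational curve in a closed symplectic $4$-manifold $Z$, whose only singular point is a $(2,3)$-cusp, and let $C^2>0$. Then $Z$ is rational. If $Z\setminus C$ contains no symplectic $(-1)$-sphere, then $c_1(Z)=C$.
\end{theorem}

A \emph{$(-1)$-class} is the class of a symplectically embedded sphere of square $-1$. The set of $(-1)$-classes is invariant under symplectic deformation, and each has a stable $J$-holomorphic representative of genus zero for every tame $J$. An embedded representative is unique and varies smoothly with $J$ \cite{Mc,We}.

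\begin{lemma}\label{lem:minimal}
Let $J_s$, $s\in S$, be tamed in a class $a$ which is independent of $s$, with $S$ connected. Suppose that a class $F$ with $F^2=0$ is represented by an embedded $J_s$-holomorphic sphere for every $s$. Then one of the following holds.
\begin{enumerate}[\rm (i)]
\item Some $(-1)$-class $E$ with $E\cdot F=0$ has an embedded $J_s$-holomorphic representative for every $s$.
\item For every $s$, the $J_s$-holomorphic spheres in the class $F$ are the fibres of a sphere bundle.
\end{enumerate}
\end{lemma}

\begin{proof}
Every $J_s$-holomorphic curve has nonnegative intersection with $F$. Consider a stable curve of genus zero whose class is orthogonal to $F$ and has $c_1>0$. All its components are orthogonal to $F$, and one of them covers a simple sphere $\Gamma$ with $c_1\cdot\Gamma>0$. As $b_2^+=1$, we have $\Gamma^2\le0$, with equality only if $\Gamma$ is proportional to $F$. By adjunction, $\Gamma$ is embedded, and it is either a $(-1)$-sphere or a sphere in the class $F$.

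Let $\cE$ be the set of $(-1)$-classes $E$ with $E\cdot F=0$ and $a\cdot E<a\cdot F$. It is finite by Gromov compactness. If $\cE\neq\emptyset$, take $E\in\cE$ of least area. For any stable curve in the class $E$, the sphere $\Gamma$ then lies in $\cE$ and uses up all the area, so (i) holds. If $\cE=\emptyset$, the same reasoning shows that every stable curve in the class $F$ is an embedded sphere, so (ii) holds.
\end{proof}

We shall use two kinds of convexity. The first is due to S\'evennec \cite{Au}. Let a form $\omega$ on a vector space tame $J$. The $\omega$-tame complex structures are the $(1+P)J(1+P)^{-1}$, where $P$ is $J$-antilinear and $\omega((1+P)v,(1+P)Jv)>0$ for all $v\ne0$. This expression is concave in $P$. Scaling $P$ therefore joins $J$ to any other tame structure through tame structures. Every subspace which is complex for both stays complex. We refer to this as \emph{interpolation}.

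The second is a variant of the fibred structures of Siebert and Tian \cite{ST}. Let $\pi$ be a smooth submersion from a $4$-manifold to a Riemann surface, and fix complex structures on its fibres. Call $J$ \emph{adapted} if it induces the given structures on the fibres and the orientation of the base on their normal spaces. We do not require $\pi$ to be holomorphic. Let $z$ be a holomorphic coordinate on the base and $w$ a fibrewise holomorphic coordinate. The adapted structures are those with
\begin{equation}\label{eq:adapted}
T^{0,1}=\langle\,\partial_{\bar w},\ \partial_{\bar z}+f\,\partial_z+g\,\partial_w\,\rangle,\qquad |f|<1 .
\end{equation}
A new fibre coordinate $w'(z,w)$ replaces $g$ by $w'_{\bar z}+fw'_z+gw'_w$, and a new coordinate $z$ rescales $f$ and $g$. These changes are affine in $(f,g)$. Hence convex combinations of adapted structures are well defined.

\begin{lemma}\label{lem:convex}
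A convex combination of integrable adapted structures, with coefficients pulled back from the base, is integrable. A local section of $\pi$ which is holomorphic for several adapted structures is holomorphic for their convex combinations.
\end{lemma}

\begin{proof}
The bracket of the two vector fields in \eqref{eq:adapted} is $f_{\bar w}\partial_z+g_{\bar w}\partial_w$. So $J$ is integrable if and only if $f$ and $g$ are holomorphic in $w$. The section $w=h(z)$ is holomorphic if and only if
\begin{equation}\label{eq:section}
g=h_{\bar z}+f\,h_z\qquad\text{along } w=h(z).
\end{equation}
Both conditions are affine in $(f,g)$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $C_s\subset Z$ be a family of closed $J_s$-holomorphic curves whose components are smooth and meet in transverse double points, and let $C\subset S\times Z$ be their union. Suppose that $J$ is integrable near a closed set $\Lambda\subset S\times Z$. Then there are arbitrarily $C^0$-small homotopies of $J$ which keep $C_s$ holomorphic, are constant on a fixed neighbourhood of $\Lambda$, and end at a family which is integrable near $\Lambda\cup C$.
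\end{lemma}

\begin{proof}
Replace $\Lambda$ by a small closed neighbourhood of itself. Cover $C$ by families of charts in which the branches of $C_s$ are coordinate planes. By the Newlander--Nirenberg theorem with parameters \cite{NW}, we may assume that the charts which meet some neighbourhood $O$ of $\Lambda\cap C$ are holomorphic. Let $\nabla^i$ be the flat connections of the charts, and $\chi_i$ a subordinate partition of unity on $C$. For $x\in C$, let $e_x$ be the exponential map at $x$ of the connection $\sum\chi_i(x)\nabla^i$. The coefficients of this combination are constants. Hence $e_x$ is holomorphic for $x\in O$. For every $x$ it maps the tangent plane of each branch into that branch.

At a node $x$, push the constant structure $J(x)$ forward by $e_x$. We get an integrable germ for which $C_s$ is holomorphic. It equals $J$ at $x$, and equals $J$ near $x$ if $x\in O$. Interpolate from $J$ to this germ in a small ball. After this we may add the nodes to $\Lambda$ and treat one component at a time. So assume that $C_s$ is smooth.

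Choose a complex complement $\nu$ of $TC_s$. The maps $e_x|_{\nu_x}$ identify a neighbourhood of $C_s$ with a disc bundle in $\nu$. Over $O$, the structure $J$ is integrable and adapted to the projection of this bundle. A family of holomorphic structures on the line bundles $\nu$ gives a second integrable adapted structure $J_\nu$, defined over all of $C$. It equals $J$ along the zero section. Let $\chi$ be a cutoff function on $C$, supported in $O$ and equal to $1$ near $\Lambda\cap C$. By Lemma~\ref{lem:convex}, the combination of $J$ and $J_\nu$ with coefficients $\chi$ and $1-\chi$ is integrable. It equals $J$ along $C$ and near $\Lambda\cap C$. Now interpolate from $J$ to it in a thin tube around $C$.
\end{proof}

If $J$ is integrable near a family $E_s$ of embedded $(-1)$-spheres, we can contract them holomorphically. The result is again a smooth family. Indeed, $E_s$ has strictly pseudoconvex neighbourhoods with $H^1(\cO)=0$, so the functions which define the contraction can be chosen smoothly in $s$ \cite{Ha}.

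\begin{lemma}\label{lem:blow}
Let $\beta\colon (Z,J)\to(Z',J')$ be such a contraction, with exceptional curve $E$. If $J$ is tamed in the class $a$, then $J'$ is tamed in the class $\beta_*a$. If $J'$ is tamed in the class $a'$, then $J$ is tamed in the class $\beta^*a'-\delta E$ for small $\delta>0$.
\end{lemma}

\begin{proof}
Let $\omega$ tame $J$. In a holomorphic coordinate ball around $p=\beta(E)$, the $(1,1)$-part of the closed current $\beta_*\omega$ is bounded below by a positive multiple of the Euclidean form. Write $\beta_*\omega=d\lambda$ there, with $\lambda$ smooth away from $p$. Let $\lambda_\epsilon$ be a mollification of $\lambda$, and $\chi$ a cutoff function equal to $1$ near $p$. The form $d\lambda_\epsilon$ has the same lower bound, and $\lambda_\epsilon\to\lambda$ smoothly away from $p$. So $\beta_*\omega+d(\chi(\lambda_\epsilon-\lambda))$ is smooth and tames $J'$ for small $\epsilon$.

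For the converse, add to $\beta^*\omega'$ a small multiple of a curvature form of $\cO(-E)$ which is positive on $E$.
\end{proof}

\section{Quotient singularities}\label{sec:sing}

Let $V$ be as in Theorem~\ref{thm:main}. In the quotient case we take $G\subset U(2)$ without reflections, and use the $\C^*$-action by scalars, made effective. By Pinkham \cite{Pi1}, the coordinate ring of $V$ is
$$R=\bigoplus_{k\ge0}H^0(\C P^1,\lfloor k\Delta\rfloor)$$
for a $\Q$-divisor $\Delta$. The singularity is rational, which means that $H^1(\lfloor k\Delta\rfloor)=0$ for all $k\ge0$. We write $\omega_0=dd^c\rho$. For a quotient, $\rho$ is a constant multiple of $|v|^2$. In case (b), $\rho$ is the square norm of a negatively curved metric on the Seifert line bundle, so that $(V\setminus0,\omega_0)$ is again the symplectization of the link.

Let $\overline V=\operatorname{Proj}R[x_0]$, and let $\overline D\cong\C P^1$ be its curve at infinity. We resolve the singular points on $\overline D$ minimally, and make the further blow-ups described below. This gives a projective surface $(Z_0,J_0)$ and a tree $D$ of rational curves with $Z_0\setminus D=V$. The tree consists of the proper transform $D_0$ of $\overline D$ and two or three strings, called arms. The arms lie over points of $\overline D$ which we call \emph{marked}. We fix an ample divisor $A=\sum a_iD_i$ on $Z_0$ with all $a_i>0$.

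We say that $D$ has a \emph{good ruling} if some subtree $\Phi\subset D$ can be blown down to a smooth rational curve of square zero whose total transform $F$ satisfies
$$F\cdot D\le3,\qquad F\cdot D_i\le2\quad\text{for all } i .$$
Here $D$ is taken reduced. Note that $F$ is supported on $D$.

\subsubsection*{{\it 1. Cyclic quotient singularities}}
Let $V=\frac1n(1,q)$ with $0<q<n$. The surface $\overline V$ is toric, with lattice $\Z^2+\Z\frac1n(1,q)$ and rays through $e_1$, $e_2$ and $-e_1-e_2$. We mark the two torus fixed points of $\overline D$. If $q=1$ they are smooth points, and we blow them up. For every $q$, the ray of $D$ next to $e_2$ then passes through $\frac1n(-1,n-q)$. So by blowing up nodes of $D$ we can make $-e_1$ span a ray. The rays in the open lower half plane now give a complete fibre $\Phi\subset D$ of a toric ruling, and $F\cdot D=1$.

\medskip
In all other cases the minimal resolution of $V$ has a central curve of square $-b\le-2$ and three arms, given by the continued fractions of $n_i/q_i$. We have $\Delta\sim bp-\sum (q_i/n_i)p_i$, where the $p_i$ are the marked points. At infinity $D_0^2=b-3$, and the arms are given by the continued fractions of $n_i/(n_i-q_i)$; see \cite{Pi1} or the tables in \cite{BO}. The quotient singularities are those for which $(n_1,n_2,n_3)$ is $(2,2,n)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$ \cite{Br1}.

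\subsubsection*{{\it 2. Singularities with $b\ge3$}}
Blow up a node on $D_0$ repeatedly until $D_0^2=0$. Then $F=D_0$ is a good ruling, with $F\cdot D=3$.

\subsubsection*{{\it 3. Dihedral singularities with $b=2$}}
Here $D_0^2=-1$, and two of the arms are single $(-2)$-curves $D_1$, $D_2$. The class $F=D_1+2D_0+D_2$ is a good ruling. It has intersection number $2$ with the first curve of the third arm, and $F\cdot D=2$.

\subsubsection*{{\it 4. Tetrahedral, octahedral and icosahedral singularities with $b=2$}}
The first arm is a single $(-2)$-curve $D_1$. If $2q_i\le n_i$ for $i=2$ or $i=3$, then that arm begins with a $(-2)$-curve $D_2$, and $F=D_1+2D_0+D_2$ is a good ruling with $F\cdot D=2+1$. Otherwise $(n_2,q_2)=(3,2)$, and $(n_3,q_3)$ is $(3,2)$, $(4,3)$, $(5,4)$ or $(5,3)$. These are $E_6$, $E_7$, $E_8$ and the icosahedral singularity called $I_7$ in \cite{BO}.

\medskip
Thus $D$ has a good ruling for every singularity in Theorem~\ref{thm:main} except $I_7$.

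\subsubsection*{{\it Smoothings and framed pairs}}
The space $T^1_V$ of first order deformations is negatively graded. To see this, recall that it embeds in $H^1(V\setminus0,\Theta)$ \cite{Sc}. For a quotient, the latter is the invariant part of the span of the classes $x^{-i}y^{-j}\partial_x$ and $x^{-i}y^{-j}\partial_y$ with $i,j\ge1$. In case (b), the Euler sequence bounds its part of degree $k$ by $H^1(\lfloor k\Delta\rfloor)$ and $H^1(\lfloor k\Delta-K_{\C P^1}-\sum(1-1/n_i)p_i\rfloor)$. Both vanish for $k\ge0$, because $\deg\lfloor k\Delta\rfloor\ge0$.

Hence $\Def(V)$ is represented by an affine cone with a contracting $\C^*$-action, and we take $\Sm(V)$ inside this cone. This does not change its homotopy type. By openness of versality, $\Sm(V)$ is a complex manifold.

An \emph{affine pair} is a smooth projective surface $Z$ with a normal crossing divisor of rational curves which has the labelled weighted graph of $D$ and meets every curve in $Z$. We denote this divisor by $D$ too. Contracting the arms gives a normal surface $\overline Z$, on which the image $\overline D$ of $D_0$ is ample by Nakai's criterion. All our blow-ups had their centres at marked points or nodes, so $(Z,D)$ is determined by $(\overline Z,\overline D)$ and the marked points. Filter the coordinate ring of $Z\setminus D$ by pole order along $D_0$. A \emph{framing} is an isomorphism of the associated graded ring with $R$ which respects the labelled marked points.

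\begin{theorem}[Pinkham \cite{Pi2}, Looijenga {\cite[Appendix]{Lo}}]\label{thm:Pinkham}
The graded semiuniversal family over $\Def(V)$ has a fibrewise compactification by $\overline D$ which is locally trivial along $\overline D$. Over $\Sm(V)$, the resulting family $(Z_t,D)$ is the universal family of framed affine pairs. That is, $\Sm(V)$ is their fine moduli space.
\end{theorem}

The universal property also holds for $C^\infty$ families. By Kuranishi's theorem \cite{Ku} these are locally pulled back from holomorphic families, and the local classifying maps and isomorphisms agree by uniqueness.

Let $\T$ be the group of graded automorphisms of $R$ which fix the marked points. It is $\C^*$ if there are three marked points, and the torus $(\C^*)^2$ in the cyclic case. It acts on $(Z_0,D)$.

\begin{lemma}[cf.\ {\cite[Section 8]{SSW}}]\label{lem:framing}
An affine pair with $b_1(Z)=0$ has a framing, and its framings form a $\T$-torsor.
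\end{lemma}

\begin{proof}
Near a marked point, $(\overline Z,\overline D)$ is the cyclic quotient of $\C^2$ with a coordinate axis which is determined by the arm. So the sheaf of algebras $\bigoplus\cO(k\overline D)/\cO((k-1)\overline D)$ on $\overline D$ is locally the same as for $\overline V$. It is therefore of the form $\bigoplus\cO(\lfloor k\Delta'\rfloor)$, where $\Delta'$ has the same fractional parts as $\Delta$ and has degree $\overline D{}^2=\deg\Delta$. As there are at most three marked points, we may take $\Delta'=\Delta$.

Starting from $H^1(\overline Z,\cO)=0$ and using $H^1(\lfloor k\Delta\rfloor)=0$, we get $H^1(\cO(k\overline D))=0$ for all $k\ge0$ by induction. Hence the associated graded ring is $R$. The second assertion follows from the definition of $\T$.
\end{proof}

We have to compare framings with their smooth counterparts. Let $\cG$ be the group of germs along $D$ of orientation preserving diffeomorphisms of $Z_0$ which preserve each $D_i$ with its orientation.

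\begin{lemma}\label{lem:germ}
The inclusion $\T\to\cG$ is a weak homotopy equivalence.
\end{lemma}

\begin{proof}
Let $\cG_i$ be the group of oriented automorphisms of the normal bundle of $D_i$ which cover an oriented diffeomorphism of $D_i$ fixing the nodes. At each node of $D_i$ there is an evaluation fibration $\cG_i\to GL_2^+(\R)\times GL_2^+(\R)$. Linearize germs first at the nodes and then along the components. By uniqueness of tubular neighbourhoods, this identifies $\cG$ up to weak equivalence with the fibre product of the $\cG_i$ over the nodes.

The space of maps $S^2\to GL_2^+(\R)$ is homotopy equivalent to a circle. By Smale's theorem, the group of oriented diffeomorphisms of $S^2$ fixing $m$ points is equivalent to a circle for $m=1,2$, and is contractible for $m=3$. So if $D_i$ has at most two nodes, $\cG_i$ is equivalent to the $2$-torus of rotations of the base and the fibres, and evaluation at a node is an equivalence. Removing the curves of the arms one at a time from their free ends, we get $\cG\simeq\cG_0$. The same description shows that $\T\to\cG_0$ is an equivalence.
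\end{proof}

For $t\in\Sm(V)$, the path $r\cdot t$, $0\le r\le1$, joins the vertex of $\Def(V)$ to $t$. Parallel transport along this path, for a connection tangent to the components of $D$, gives a germ of diffeomorphism along $D$,
$$\theta_t\colon (Z_0,D)\longrightarrow(Z_t,D).$$
We choose it smoothly in $t$. The degeneration along the path is the one defined by the pole order filtration, and the framing only serves to identify its central fibre with $Z_0$. Since connections form a convex set, changing the framing by an element of $\T$ changes $\theta_t$ by the action of that element on $Z_0$, up to an isotopy depending smoothly on the element.

\section{Compactification of families of symplectic fillings}\label{sec:compact}

Adding $D$ at infinity to an exact filling $X$ gives a closed manifold $Z$ which contains a neighbourhood of $D$ in $Z_0$. Fix such a $Z$, and put $X=Z\setminus D$. Let $\cS$ be the space of exact symplectic forms on $X$ which equal $\omega_0$ near infinity. Since $H^1(L;\R)=0$, Moser's argument applies with compact supports. So the homotopy quotient of $\cS$ by $\Diff_c(X)$ is the part of $\Fill(V)$ with underlying manifold $X$.

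Let $\cA$ be the space of almost complex structures on $Z$ for which the $D_i$ are holomorphic, with their given orientations, and which are tamed in a class in the real span of the $D_i$. These are the classes which vanish on $X$. Let $\cA_A\subset\cA$ consist of the structures tamed in the class $A$, and let $\cA_0\subset\cA$ consist of those which equal $J_0$ near $D$.

\begin{proposition}\label{prop:spaces}
We have $\cA_0\subset\cA_A\subset\cA$, and both inclusions are weak homotopy equivalences. The space of pairs $(\omega,J)\in\cS\times\cA_0$ such that $\omega$ tames $J$ on $X$ projects to both factors by weak homotopy equivalences.
\end{proposition}

\begin{proof}
Let $\varphi=-\log\|s_A\|^2$, where $s_A$ is the canonical section of $\cO(A)$ on $Z_0$ and the metric has positive curvature. Near $D$, both $\rho$ and $\varphi$ are strictly plurisubharmonic and tend to infinity. Let $\psi$ be one of them.

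Suppose that $J=J_0$ near $D$, and that an exact form $d\lambda$ tames $J$ on $X$. Take $c$ large. Let $h$ be a convex function which is constant below $c$ and has slope $1$ above $c+1$. Let $\chi$ be a cutoff function which equals $1$ outside $\{\psi>c+1\}$ and $0$ on $\{\psi\ge c+2\}$. Then
$$\epsilon\,d(\chi\lambda)+dd^c h(\psi)$$
tames $J$ for small $\epsilon>0$. For $\psi=\rho$ this form lies in $\cS$. For $\psi=\varphi$ it extends to a taming form on $Z$ of class $A$, with the usual normalization of $d^c$. Thus $\cA_0\subset\cA_A$, and $\cA_0$ consists exactly of the structures which equal $J_0$ near infinity and are tamed by an element of $\cS$. Taming is an open condition and is convex in each variable separately. This proves the last assertion.

Now let $J_s$ be a family in $\cA$ over a disc, which lies in $\cA_0$ near the boundary, and let $\omega_s$ be taming forms. We deform it into $\cA_0$, relative to the boundary and without changing the classes $[\omega_s]$. This will show that both $\cA_0\subset\cA$ and $\cA_0\subset\cA_A$ are equivalences.

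On each $D_i$ choose three points which include the nodes. The oriented diffeomorphisms fixing them act simply transitively on the contractible space of complex structures on $D_i$ \cite{EE}. So after applying a family of isotopies of $(Z,D)$ to $J_s$ and $\omega_s$, we have $J_s=J_0$ on every $TD_i$.

Along $D$, put $\gamma=\frac12(1-J_0J_s)$. Then $\gamma J_s=J_0\gamma$, and $\gamma$ is the identity on each $TD_i$ and at the nodes. On the normal bundle of $D_i$ it has positive eigenvalues, so the segment from $1$ to $\gamma$ consists of automorphisms. Change $\gamma$ by a $C^0$-small amount so that it is the identity near the nodes, and realize this segment as the derivative of an isotopy which fixes $D$ pointwise. After this isotopy $\omega_s$ tames $J_0$ along $D$, and hence near $D$. Finally interpolate from $J_s$ to $J_0$ near $D$. None of these steps changes $J_s$ for $s$ near the boundary.
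\end{proof}

In the rest of this section we prove the following statement.

\begin{theorem}\label{thm:integrable}
Suppose that $D$ has a good ruling, or that $V=I_7$. Let $J_s$ be a family in $\cA_A$ over a disc $S$, integrable for $s$ near $\partial S$. Then $J_s$ is homotopic in $\cA$, relative to a neighbourhood of $\partial S$, to a family of rational complex surfaces.
\end{theorem}

\subsection{Divisors with a good ruling}\label{sec:ruled}

Here we use only that the $J_s$ are tamed by forms $\omega_s$ in a single class which is supported on $D$.

\medskip\noindent{\bf Step 1. Reduction to a sphere bundle.}
By Lemma~\ref{lem:local} we may assume that $J$ is integrable near
$$\Lambda=(\partial S\times Z)\cup(S\times D).$$
Blow $\Phi$ down to a smooth sphere in the class $F$. By Lemma~\ref{lem:blow} the new family is again tamed in a single class, so Lemma~\ref{lem:minimal} applies. In case (i) of that lemma, make $J$ integrable near the spheres $E_s$ by Lemma~\ref{lem:local}, relative to the image of $\Lambda$. Then add these spheres to $\Lambda$ and contract them. Each contraction lowers $b_2$, so eventually we reach case (ii). We obtain smooth families of maps
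$$Z\xrightarrow{\ \beta_s\ }Z'\xrightarrow{\ \pi_s\ }\Sigma,$$
where $\pi_s$ is a sphere bundle with holomorphic fibres. The structure on $Z'$ is integrable near the images of $D$ and of all contracted curves.

Each modification took place away from the earlier centres and was arbitrarily $C^0$-small. So it lifts to a homotopy on $Z$ which is tamed by $\omega_s$ and keeps $D$ holomorphic. Since $F$ has positive area, some sphere $D_i$ has $F\cdot D_i>0$. Hence $\Sigma$ is a sphere.

\medskip\noindent{\bf Step 2. The special fibres.}
Call a fibre of $\pi_s$ \emph{special} if it contains
\begin{enumerate}[\rm (1)]
\item the image of a contracted curve or of a node of $D$, or
\item the image of a critical point of $\pi_s\beta_s|_{D_i}$, where $F\cdot D_i=2$.
\end{enumerate}
The points in (1) form finitely many smooth sections of $S\times Z'\to S$. These sections may meet each other.

The same is true of the points in (2). Indeed, near such a point take holomorphic coordinates $(z,w)$ in which the fibre through it is $z=0$. The local intersection number of $\beta_s|_{D_i}$ with this fibre is exactly $2$. So $z\circ\beta_s=cu^2+O(|u|^3)$ with $c\neq0$, where $u$ is a coordinate on $D_i$. The fibres are tangent to $\partial_w+O(|z|)\partial_z$. Hence the component of $d\beta_s|_{TD_i}$ normal to the fibres is $(2cu+O(|u|^2))\,du$. Thus the critical points are positive transverse zeros of a section of a complex line bundle on $D_i$. They vary smoothly, and their number is fixed.

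For each of these sections in turn, apply Lemma~\ref{lem:local} to the family of fibres through it, relative to the image of $\Lambda$ and to the fibres already treated. The fibration changes at each stage. However, the fibres already treated remain fibres, and their intersections with the image of $D$ are unchanged. At the end $J$ is integrable near all special fibres, and its lift to $Z$ is still tamed by $\omega_s$.

\medskip\noindent{\bf Step 3. The remaining fibres.}
Fix a complex structure on $\Sigma$. Then $J_s$ is adapted to $\pi_s$. Let $\Xi\subset S\times\Sigma$ be the union of $\partial S\times\Sigma$ and the set of points under special fibres. It is closed, and $J$ is integrable over a neighbourhood of it.

Near a point outside $\Xi$, choose a fibrewise holomorphic trivialization of the sphere bundle. The image of $D$ consists there of disjoint sections $w=h_k(z)$, and their number is $F\cdot D\le3$. The values of a holomorphic vector field on $\C P^1$ can be prescribed at any three points. So there is a fibrewise holomorphic vector field $g\,\partial_w$, smooth in $(s,z)$, with $g=\partial_{\bar z}h_k$ along each section. Together with $f=0$ it defines an integrable adapted structure, and the sections are holomorphic for it by \eqref{eq:section}.

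Patch these local structures together with a partition of unity on $S\times\Sigma$, using $J$ itself near $\Xi$. By Lemma~\ref{lem:convex} the result $J^1$ is integrable. Let $J^\tau$, $0\le\tau\le1$, be the segment of adapted structures from $J$ to $J^1$. It keeps the image of $D$ holomorphic, and it is constant over a neighbourhood of $\Xi$. It therefore lifts to $Z$. The surface $(Z,J^1_s)$ is a blow-up of a ruled surface over a sphere, so it is rational.

\medskip\noindent{\bf Step 4. Taming forms.}
The last homotopy is not small, so we must check that it stays in $\cA$. We use the argument of Thurston and Gompf \cite{Go}. Let $\sigma_s$ be the pull-back to $Z$ of an area form on $\Sigma$ of total area $1$. Then $\sigma_s(v,J_s^\tau v)\ge0$ for every tangent vector $v$. Equality holds only if $v$ lies in the kernel of $d(\pi_s\beta_s)$, and for such $v$ we have $J_s^\tau v=J_sv$. By compactness, $\omega_s+N\sigma_s$ tames $J_s^\tau$ for all $s$ and $\tau$ once $N$ is large. Its class is $[\omega_s]+NF$, which is supported on $D$. This proves Theorem~\ref{thm:integrable} for divisors with a good ruling.

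\subsection{The icosahedral singularity $I_7$}\label{sec:I7}

Here $D_0^2=-1$, and the arms have weights $(-2)$, $(-3)$ and $(-3,-2)$. We reduce this case to the simple singularity $D_5$, whose arms are $(-2)$, $(-3)$ and $(-2)$.

Make $J$ integrable near $D$. As in \cite{BO}, contract $D_0$ and the first two arms. We get a family $Z'$ which contains a cuspidal curve $\widetilde C$ of square $3$ and a $(-2)$-curve $C'$ meeting it once. The taming class is a combination of $\widetilde C$ and $C'$ with positive coefficients.

For one value of $s$, take a maximal disjoint set of symplectic $(-1)$-spheres $E_j$ in $Z'\setminus\widetilde C$. By Theorem~\ref{thm:OO}, $Z'$ is rational and $c_1=\widetilde C-\sum E_j$. Each $E_j$ has positive area, so $E_j\cdot C'>0$. Since $c_1\cdot C'=0$, there is exactly one of them, say $E$. Thus
$$c_1(Z')=\widetilde C-E,\qquad E\cdot C'=1.$$
For any $s$, the components of a stable curve in the class $E$ lie in the negative definite lattice $\widetilde C^\perp$. One of them has $c_1>0$, and so covers a $(-1)$-sphere $E'$. Then $E\cdot E'=-1$ and $(E-E')^2=0$, so $E'=E$. Hence $E$ has an embedded representative for every $s$.

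Make $J$ integrable near $E$, and contract $E$ and then $C'$. We get a family $Y$ with a cuspidal curve $C$, where $c_1(Y)=C$ and $C^2=4$, and this family is tamed in the class $C$. The manifold $Z'$ is recovered by blowing up a smooth point $x$ of $C$, and then a complex direction $\ell\subset T_xY$ transverse to $C$.

The manifold $Y$ is $\C P^2\#5\overline{\C P}{}^2$. Choose an orthogonal basis $\varepsilon_1,\dots,\varepsilon_5$ of $C^\perp\otimes\Q$ with $\varepsilon_i^2=-1$, such that the roots of $C^\perp$ are $\pm\varepsilon_i\pm\varepsilon_j$. The sixteen $(-1)$-classes are then $\frac14C+\frac12\sum\pm\varepsilon_i$, with a fixed parity of signs. The classes of embedded holomorphic spheres of square zero are among the $\frac12C\pm\varepsilon_i$; we call such spheres \emph{conics}.

Let $J$ be tamed in the class $C$, with $C$ holomorphic. Every $J$-holomorphic curve has $c_1\ge1$. So all sixteen $(-1)$-classes have embedded representatives, which we call \emph{lines}. Each line meets $C$ transversally at one smooth point, and two distinct lines have intersection number at most $1$. Hence the lines determine sixteen \emph{distinct} pairs $(x,\ell)$. Call every other pair \emph{allowed}. The pair which comes from $Z'$ is allowed, since otherwise the proper transform of a line would be disjoint from $\widetilde C\cup C'$ and have zero area. We need the converse.

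\begin{lemma}\label{lem:I7}
Let $J$ on $Y$ be tamed in the class $C$ and integrable near the holomorphic curve $C$, and let $(x,\ell)$ be allowed. Then the structure on the double blow-up $Z'$ is tamed in a class in the span of $\widetilde C$ and $C'$.
\end{lemma}

\begin{proof}
Write $E_x=C'+E$, so that $\widetilde C=C-E_x$. We first find the irreducible curves in $Z'$ with $c_1\le0$. One of them is $C'$. Any other has class $\Gamma-mE_x-m'E$, where $\Gamma$ is a curve in $Y$ with $d=C\cdot\Gamma\ge1$, and where $m\ge m'\ge0$ and $m+m'\ge d$. Since $b_2^+=1$, we have $\Gamma^2\le d^2/4$. Adjunction then gives
$$m(m-1)+m'(m'-1)\le\Gamma^2-d+2\le d^2/4-d+2 .$$
The left side is at least $d^2/2-d$, so $d\le2$, and then $m\le1$. Hence $\Gamma$ is a line through $x$, or a conic tangent to $\ell$ at $x$. As $(x,\ell)$ is allowed, all these curves have $c_1=0$ in $Z'$.

Two such conics have intersection number at least $2$, so their classes are $\frac12C+\varepsilon_i$ and $\frac12C-\varepsilon_i$ for one $i$. Two lines meet only if their signs differ in four places, so at most two lines pass through $x$. If there are two, their sum has class $\frac12C\pm\varepsilon_i$ for some $i$, and every conic through $x$ has class $\frac12C\mp\varepsilon_i$. In every case the classes $\Gamma$ lie in the span of $C$, one $\varepsilon_i$ and one line. So there is a root $\alpha=\varepsilon_j\pm\varepsilon_k$, with $j,k\ne i$, which is orthogonal to all of them.

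Put $F_\pm=c_1(Z')\pm\alpha$. Then $F_\pm^2=0$ and $c_1\cdot F_\pm=2$. We claim that $F_\pm$ is nonnegative on every irreducible curve. It vanishes on those with $c_1\le0$. It is nonnegative on those of nonnegative square, because $b_2^+=1$. Any other curve $E'$ is a $(-1)$-sphere. Its projection to $c_1^\perp$ has square $-3/2$, so $|\alpha\cdot E'|\le\sqrt3$, and the integer $F_\pm\cdot E'=1\pm\alpha\cdot E'$ is nonnegative.

The classes $F_\pm$ are fibre classes of conic bundles on a del Pezzo surface of degree $2$, and so have Gromov--Witten invariant $1$. There are only countably many curves of negative square, so we can take a stable curve in the class $F_\pm$ through a point on none of them. By the claim, the component through this point is orthogonal to $F_\pm$. It is therefore proportional to $F_\pm$, and by adjunction it is an embedded sphere in that class. A neighbourhood of this sphere is fibred by holomorphic spheres. Pulling back a bump form from the base, we get a closed form of class $F_\pm$ which is nonnegative on complex lines. The average $\eta$ of the two forms has class $\widetilde C-E$.

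By Lemma~\ref{lem:blow}, for suitable small $\delta,\delta'>0$ there is a taming form $\omega$ of class
$$C-\delta E_x-\delta'E=\widetilde C+(1-\delta)C'+(1-\delta-\delta')E .$$
The form $\omega+(1-\delta-\delta')\eta$ has the required properties.
\end{proof}

We can now finish the proof of Theorem~\ref{thm:integrable}. Resolving the cusp of $(Y,C)$ gives the divisor of the singularity $D_5$, which has a good ruling. Section~\ref{sec:ruled} gives a homotopy from this family to an integrable one. Apply Lemma~\ref{lem:local} over $S\times[0,1]$ to make the whole homotopy integrable near the divisor, without changing it over the boundary. Then contract back to the cusp. We get structures on $Y$ over $S\times[0,1]$, and they are tamed in the class $C$ by Lemma~\ref{lem:blow}.

The sixteen excluded pairs vary smoothly and remain distinct. So the allowed pairs form a fibre bundle over $S\times[0,1]$. Extend the given section $(x,\ell)$ from $S\times0$, constantly for $s$ near $\partial S$. Blow up twice along this section, and resolve the cusp. By Lemmas~\ref{lem:I7} and~\ref{lem:blow}, each resulting structure is tamed in a class supported on $D$. Trivializing this bundle of pairs along $[0,1]$, we obtain the required homotopy in $\cA$. \qed

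\section{Conclusion}\label{sec:conclusion}

We now combine Sections~\ref{sec:sing} and~\ref{sec:compact}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $Z$ as in Section~\ref{sec:compact}. Let $\cP$ be the space of pairs $(t,\phi)$, where $t\in\Sm(V)$ and $\phi\colon Z\to Z_t$ is a diffeomorphism which equals $\theta_t$ near $D$. It is a principal $\Diff_c(X)$-bundle over a union of components of $\Sm(V)$. The divisor $A$ is ample on every affine pair, by Nakai's criterion. So pulling back the complex structure defines an equivariant map
$$\kappa\colon\cP\longrightarrow\cA_A\subset\cA .$$

On homotopy quotients, $\kappa$ corresponds to $\mu$ under Proposition~\ref{prop:spaces}. Indeed, by the $\C^*$-action we may take $t$ close to the vertex. Then $\theta_t$ is defined on $\{\rho\ge1\}\cup D$, and the complex structure of $Z_t$ is $C^\infty$-close to $J_0$ there. Cutting it off to $J_0$ is a small homotopy in $\cA$, and the result is tamed by the form of the completed Milnor fibre. It therefore suffices to show that $\kappa$ is a weak homotopy equivalence for every $Z$.

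Let $J_s$ be a family in $\cA$ over a disc $S$ of any dimension, including zero, with a lift to $\cP$ near $\partial S$. We must deform it, relative to $\partial S$, so that the lift extends. By Proposition~\ref{prop:spaces} we may assume that the family lies in $\cA_A$. By Theorem~\ref{thm:integrable} we may then assume that each $(Z,J_s)$ is a rational surface. There is a taming form which is exact on $X$, so every curve meets $D$. Thus we have a family of affine pairs.

By Lemma~\ref{lem:framing}, their framings form a principal $\T$-bundle over $S$. The germs of diffeomorphisms $(Z_0,D)\to(Z,D)$ form the trivial bundle $S\times\cG$. By Theorem~\ref{thm:Pinkham}, a framing determines a point $t\in\Sm(V)$ and an isomorphism $\iota\colon Z_t\to(Z,J_s)$, and hence a germ $\iota\circ\theta_t$. This defines a map from the first bundle to the second. It is a weak equivalence on fibres, by Lemma~\ref{lem:germ} and the discussion which follows it.

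Over $\partial S$ we are given framings which map to the identity germ. So they extend to framings over $S$ whose germs $\iota_s\circ\theta_{t(s)}$ are homotopic to the identity, relative to $\partial S$. Extend this homotopy to isotopies $\psi_s^\tau$ of $(Z,D)$ which are trivial over $\partial S$ and satisfy $\psi_s^0=\mathrm{id}$ and $\psi_s^1=\iota_s\circ\theta_{t(s)}$ near $D$. Then $(\psi_s^\tau)^*J_s$ is a homotopy in $\cA$, and at $\tau=1$ it has the lift $(t(s),\iota_s^{-1}\circ\psi_s^1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mcg}]
A P-resolution $W\to V$ is a partial resolution with relatively ample canonical class, whose singular points are of the kinds listed in the corollary. We use the following facts from \cite[Section~3]{KSB}. The base $U$ of the semiuniversal $\Q$-Gorenstein deformation of $W$ is smooth. It maps submersively onto the product of the corresponding bases for the singular points of $W$. It is the normalization of the component of $\Def(V)$ which corresponds to $W$.

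If a fibre $V_t$ is smooth, then $W_t\to V_t$ is an isomorphism, because a nonzero effective exceptional divisor is never relatively ample. So $\Sm_X$ is the set of $t\in U$ for which $W_t$ is smooth and contains no compact curve. A compact curve $\Gamma$ in a smooth $W_t$ is smooth and rational, with $\Gamma^2\le-3$. It persists only in complex codimension $-\Gamma^2-1\ge2$. Hence $\pi_1\Sm_X$ is the product, over the singular points of $W$, of the fundamental groups of their discriminant complements.

For a rational double point this group is the Artin group of the same type \cite{Br2}. For the other points the deformation is $\{xy=p(z^n)\}/\Z_n$, where $p$ is monic of degree $d$. The fibre is smooth exactly when the roots of $p$ are distinct and nonzero. This gives the Artin group of type $B_d$.
\end{proof}

We list some cases in which the answer is particularly simple.

\begin{enumerate}[\rm (1)]
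\item Let $X$ be the Milnor fibre of $A_n$ or $D_n$, or of the $\Q$-Gorenstein smoothing of $\frac1{dn^2}(1,dna-1)$. Then $\Sm_X$ is aspherical \cite{Br2}. So $\Symp_c(X)$ is weakly homotopy equivalent to the discrete Artin group of type $A_n$, $D_n$ or $B_d$ respectively.

\item Let $V=\frac1n(1,1)$ with $n\ge3$, and let $X$ be the disc bundle. Here $U=H^1(\C P^1,\cO(-n))=\C^{n-1}$. A nonzero class defines an affine line bundle without a section. Such a bundle contains no compact curve, since the fibrewise average of a multisection would be a section. So $\Sm_X=\C^{n-1}\setminus0$ and $\Symp_c(X)\simeq\Omega S^{2n-3}$.

\item The singularity $\frac1{19}(1,7)$ has three P-resolutions \cite{KSB}. Their singular points are $A_1$, then $\frac14(1,1)$, and then $\frac14(1,1)$ together with $\frac19(1,2)$. The symplectic mapping class groups of the three fillings are $\Z$, $\Z$ and $\Z^2$.

\item For $V=I_7$, Section~\ref{sec:I7} exhibits $\Sm(V)$ as a bundle over $\Sm(D_5)$ whose fibre is the complement of sixteen points in $\C^2$. So the symplectic mapping class group is the Artin group of type $D_5$, and the identity component of $\Symp_c(X)$ is weakly equivalent to the loop space of a wedge of sixteen $3$-spheres.
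\end{enumerate}

Finally we indicate the limits of the method. The bound $F\cdot D\le3$ is used in Step~3, and some such bound is necessary. For Seifert links with many singular fibres, Plamenevskaya and Starkston \cite{PS} found Stein fillings which are not Milnor fibres, so there $\mu$ is not even surjective on components.

For $E_6$, $E_7$ and $E_8$ we have no good ruling. One can pass from $E_6$ to $D_5$ as in Section~\ref{sec:I7}, but then only the point $x$ is chosen, and not the direction $\ell$. The sixteen excluded points of $C$ can collide, so the allowed points do not form a fibre bundle. We do not know whether $\mu$ is a weak homotopy equivalence in these three cases.

\end{document}
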